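\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\D}{\mathcal D}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\sech}{sech}

\title[Vortices in easy-plane ferromagnets]{The radial vortex is the only nonconstant entire minimizer for the easy-plane ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nonconstant maps $m\colon\R^2\to\Sph$ that minimize $\int|\nabla m|^2+m_3^2$ under compact perturbations are exactly the radial vortices of degree $\pm1$. This is the sphere-valued counterpart of Mironescu's symmetry theorem for the Ginzburg--Landau equation. It also holds in every perpendicular applied field below saturation. Without a field, the two radial vortices are moreover the only global minimizers on all sufficiently large discs with vortex boundary data. The proof uses a Pohozaev multiplier, which generates a radial transplantation that fixes the vortex and preserves its angular-energy measure. The resulting defect is convex in $\log m_3$. This gives the sharp bound $\int m_3^2\ge\pi$ for entire solutions with values in a hemisphere that reach the pole, and the equality case separates variables.
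\end{abstract}

\maketitle

\section{Introduction}

In a magnet with an easy plane, the magnetization of a vortex leaves the plane in a small core and points vertically at its center. The standard description assumes that this core is rotationally symmetric. We show that energy minimization forces the symmetry. Our tool is a Pohozaev identity whose multiplier can be interpreted through the matching of angular-energy measures that Sundqvist~\cite{Su} used for spectral partitions. We treat the plane first, then the disc, and add an applied field in Section~\ref{sec:field}.

\subsection{The planar problem and the main statements}
Write $m=(u,m_3)\in\Sph$ with $u\in\R^2\simeq\mathbb C$, and let $B_R$ be the disc of radius $R$ about the origin. The energy and its Euler--Lagrange equation are
\begin{gather}
 E(m;D)=\int_D\bigl(|\nabla m|^2+m_3^2\bigr)\,dx,\notag\\
 -\Delta m+m_3e_3=\bigl(|\nabla m|^2+m_3^2\bigr)m.\label{eq:EL}
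\end{gather}
A map $m\in H^1_{\rm loc}(\R^2;\Sph)$ is an \emph{entire minimizer} if it minimizes $E$ on every disc among maps with the same trace. Minimizers in two dimensions are smooth, and they are smooth up to the boundary when the data are smooth~\cite{SU}. By a \emph{solution} we always mean a smooth one.

We use polar coordinates $(r,\phi)$ and put $t=\log r$. A \emph{vortex} is a map
\begin{equation}\label{eq:vortex}
 m(x_0+x)=\Bigl(\sin\theta(|x|)\,\frac{Ox}{|x|},\ \pm\cos\theta(|x|)\Bigr),
 \qquad x_0\in\R^2,\quad O\in O(2),
\end{equation}
where $\theta$ increases from $0$ to $\pi/2$ on $(0,\infty)$ and solves
\begin{equation}\label{eq:ode}
 \theta_{tt}=(1-r^2)\sin\theta\cos\theta .
\end{equation}
The profile $\theta$ is constructed in Lemma~\ref{lem:profile}.

\begin{theorem}\label{thm:main}
The entire minimizers of $E$ are exactly the constants on the equator and the vortices~\eqref{eq:vortex}.
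\end{theorem}

The symmetry comes from the following statement, which does not assume minimality, stability, or any behavior at infinity.

\begin{theorem}\label{thm:sharp}
Let $m$ solve~\eqref{eq:EL} on $\R^2$, with $m_3\ge0$ and $m(x_0)=e_3$ for some $x_0$. Then
\[
 \int_{\R^2}m_3^2\,dx\ge\pi .
\]
Equality holds if and only if $m$ is a vortex centered at $x_0$.
\end{theorem}

\subsection{The disc}
On $B_R$ we prescribe
\begin{equation}\label{eq:bc}
 m(x)=(x/R,0),\qquad x\in\partial B_R .
\end{equation}
Let $m_R^\pm=(\sin\theta\,x/|x|,\pm\cos\theta)$, where now $\theta$ solves~\eqref{eq:ode} and increases from $0$ to $\pi/2$ on $(0,R)$.

\begin{theorem}\label{thm:disc}
There is a number $R_0$ with the following property. If $R\ge R_0$ or $R\le1$, then $m_R^+$ is the only solution of~\eqref{eq:EL} and~\eqref{eq:bc} on $\overline{B_R}$ with $m_3\ge0$, and $m_R^\pm$ are the only global minimizers of $E(\,\cdot\,;B_R)$ under~\eqref{eq:bc}. For every $R>0$, the map $m_R^+$ is the only solution with $m_3\ge0$ and $m(0)=e_3$.
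\end{theorem}

\begin{remark}
Large $R$ is the regime in which the core is small compared with the sample. We obtain $R_0$ by compactness, so it is not explicit. We do not prove global minimality on the disc for $1<R<R_0$. In that range the theorem reduces the question to showing that a minimizer is vertical at the center.
\end{remark}

\subsection{The idea of the proof}
Let $f=\sin\theta$. We divide the horizontal component $u$ by $f$, move the quotient towards the center by a map that preserves the measure $f^2\,dr/r$, and multiply by $f$ again. This operation fixes the vortex and respects the constraint $|u|\le1$. When we test the equation with its generator, the angular energy cancels. The singularity at the center contributes nothing if $u$ vanishes there.

The remaining terms are governed by the single function $y=\log m_3$. Their kinetic part is $y_t^2/\tanh|y|$ and their potential part is $e^{2y}$, each with a positive weight. Both are convex, and the vortex is a critical point of the resulting functional. Subtracting its tangent gives a nonnegative defect and proves Theorem~\ref{thm:sharp}. Energy comparisons then show that a nonconstant entire minimizer falls under the equality case. On the disc, a M\"obius map brings a zero of $u$ to the center, and a Pohozaev identity absorbs the error that this creates.

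\subsection{Background}
For the Ginzburg--Landau energy $\int|\nabla u|^2+\frac12(1-|u|^2)^2$, the entire minimizers have been known since the 1990s. Brezis, Merle, and Rivi\`ere proved that the potential energy is quantized~\cite{BMR}. Shafrir and Sandier showed that a nonconstant entire minimizer has degree $\pm1$~\cite{Sh,Sa}, and Mironescu proved its radial symmetry~\cite{Mi}. Pacard and Rivi\`ere obtained uniqueness on large discs~\cite{PR}. Minimality of the radial solution on every disc was recently proved by Chen, Liu, Wei, and Yang~\cite{CLWY}, and on balls of every dimension by Ignat and Nguyen~\cite{IN2}.

For the sphere-valued energy, the asymptotic theory of vortices was developed by Andr\'e and Shafrir~\cite{AS} and by Hang and Lin~\cite{HL}, who also studied radial and entire solutions. The closest result on minimality is due to Ignat and Nguyen~\cite{IN1}. They proved that $m_R^\pm$ have positive second variation and are local minimizers, leaving global minimality open. To our knowledge, neither the symmetry of entire minimizers nor the minimality of the entire vortex was known. The recent symmetry theorems for skyrmions~\cite{DMSS,Li} concern finite-energy maps with a single limiting value at infinity. A vortex has infinite energy and winds around a circle of ground states.

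\subsection{Transplantation and Mironescu's multiplier}
Sundqvist~\cite{Su} transplants functions from the disc to the sphere. His multiplier is the quotient of two radial states, his radial map matches their angular-energy measures, and uniqueness follows from the vanishing of a radial defect. Our test field can be viewed as the generator of this construction, with the vortex as both source and target state.

On the horizontal component, that generator is the multiplier in Mironescu's Pohozaev identity for $u/f$~\cite{Mi}. In the Ginzburg--Landau case every term of the identity is visibly nonnegative. This fails for the sphere, because the profile of $m_3$ decreases and the constraint couples the components. The new ingredient that restores the sign is the convexity in $\log m_3$. The M\"obius argument of Section~\ref{sec:disc} uses the same convexity through Jensen's inequality.

\subsection{Organization}
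Section~\ref{sec:transplant} derives the defect identity, and Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}. Sections~\ref{sec:entire} and~\ref{sec:disc} prove Theorems~\ref{thm:main} and~\ref{thm:disc}. Section~\ref{sec:field} treats the applied field.

\section{A radial transplantation that fixes the vortex}\label{sec:transplant}

We write $\av{\,\cdot\,}$ for the mean over $\phi$ at fixed $r$. For a profile $\theta$, set
\[
 f=\sin\theta,\qquad g=\cos\theta .
\]
If $m_3\ge0$, then $-\Delta m_3+m_3\ge0$ by~\eqref{eq:EL}. The strong maximum principle therefore gives $m_3>0$ in the interior as soon as $m$ takes the value $e_3$.

\subsection{The radial model states}
The existence of the profiles is known~\cite{HL,IN1}. We recall the argument together with the estimates that we need.

\begin{lemma}\label{lem:profile}
For $0<\rho\le\infty$, equation~\eqref{eq:ode} has a solution on $(0,\rho)$ with $\theta_t>0$, $\theta(0)=0$, and $\theta(\rho)=\pi/2$. The map $(fx/|x|,g)$ is smooth, $\theta'(0)>0$, and
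\begin{equation}\label{eq:mass}
 \int_0^\rho2rg^2\,dr+\tau=1,\qquad \tau:=\theta_t(\rho)^2 .
\end{equation}
With an absolute constant $C$,
\begin{equation}\label{eq:cot}
 \cot\theta\le\frac{\rho^2-r^2}{2\rho r}\quad(\rho<\infty),
 \qquad
 \cot\theta\le\frac Cr\,e^{-r/4}\quad(2\le\rho\le\infty).
\end{equation}
For $\rho=\infty$, the function $\theta_t$ decays exponentially in $r$, and $\tau=0$.
\end{lemma}

\begin{proof}
For $\rho<\infty$, minimize the energy among radial maps with $\theta(\rho)=\pi/2$. Replacing $\theta$ by $\arcsin|\sin\theta|$, we may assume $0\le\theta\le\pi/2$. Finite energy gives $\theta(0)=0$, so the map is a continuous weak solution and hence smooth. Uniqueness for~\eqref{eq:ode} gives $0<\theta<\pi/2$ on $(0,\rho)$ and $\theta_t(\rho)>0$. As a function of $t$, the profile is strictly convex for $r<1$ and strictly concave for $r>1$. Thus $\theta_t>0$.

By~\eqref{eq:ode}, $(f^2-\theta_t^2)_t=r^2(f^2)_t$. Integration gives~\eqref{eq:mass} and
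\begin{equation}\label{eq:speed}
 (1-r^2)f^2\le\theta_t^2\le f^2 .
\end{equation}
Hence $\tan(\theta/2)/r$ is nonincreasing. This proves $\theta'(0)>0$ and the first bound in~\eqref{eq:cot}.

Now let $\rho\ge2$. Since $g$ decreases, \eqref{eq:mass} gives $rg\le1$, so $\theta(2)\ge\pi/3$. It follows that $\cot\theta\le\sqrt3/r$ for $r\le2$. For $r\ge2$, the function $\eta=\pi/2-\theta\le\pi/6$ satisfies
\[
 \Delta\eta=(1-r^{-2})\sin\eta\cos\eta\ge\eta/4 .
\]
The maximum principle gives $\eta\le e^{1-r/2}$, which proves the second bound.

The lower bound in~\eqref{eq:speed} gives $\tan(\theta/2)\le\sqrt e\,r$ for $r\le1$, uniformly in $\rho\ge1$. We may therefore let $\rho\to\infty$ along a subsequence, keeping all these bounds. The limit has $\theta_t>0$ by the same convexity argument, and $\theta_t(r)=\int_r^\infty(s^2-1)fg\,ds/s$ decays exponentially.
\end{proof}

\subsection{Matching the angular energies}
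Consider a transplantation of the form
\[
 (\mathcal Tu)(\Theta(r),\phi)=\frac{f(\Theta(r))}{f(r)}\,u(r,\phi),
\]
which fixes $fx/|x|$ for every choice of $\Theta$. With $u=fw$ and $p(r)=\int_0^rf^2\,ds/s$, the angular energy density of $u$ is $|w_\phi|^2\,dp\,d\phi$. It is preserved when
\[
 p(\Theta(r))=p(r)-\sigma,\qquad \sigma\ge0 .
\]
Here the disc $\{p\le\sigma\}$ is discarded. The multiplier is at most one, so $\mathcal Tu$ is again the horizontal part of a map into the upper hemisphere. The derivative of this map at $\sigma=0$ is
\begin{equation}\label{eq:generator}
 (1+T)\,m_t+\frac P2\Bigl(\frac{e_3}{m_3}-m\Bigr),
 \qquad T=\frac{g^2}{f^2},\qquad P=-T_t=\frac{2g\theta_t}{f^3}>0 .
\end{equation}

We test the equation with the two vector fields in~\eqref{eq:generator}. For later use, we allow the energy $\int|\nabla m|^2+q\,m_3^2$ with a smooth weight $q>0$. Its equation is
\begin{equation}\label{eq:weighted}
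 m_{tt}+m_{\phi\phi}=r^2q\,m_3e_3-\bigl(|m_t|^2+|m_\phi|^2+r^2q\,m_3^2\bigr)m .
\end{equation}
Put
\[
 \omega=q+\tfrac12q_t,\qquad K=\av{|m_\phi|^2-|m_t|^2-r^2q(1-m_3^2)} .
\]
Taking the scalar product of~\eqref{eq:weighted} with $m_t$ and averaging gives
\begin{equation}\label{eq:K1}
 K_t=2r^2\av{\omega(m_3^2-1)} .
\end{equation}
If $m_3>0$, set $y=\log m_3\le0$. Dividing the third component of~\eqref{eq:weighted} by $m_3$ and averaging gives
\begin{equation}\label{eq:K2}
 -K=\av{y}_{tt}+\av{y_t^2+y_\phi^2+2|m_t|^2}.
\end{equation}
The angular energy $|m_\phi|^2$ enters both formulas only through $K$. The matching relation $P=-T_t$ will turn its contribution into a total derivative.

\subsection{The defect identity}
Let $y_0=\log g$ and $v=y-y_0$. For a function $F$, write
\[
 [F]=F(y)-F(y_0)-F'(y_0)v .
\]
With $\xi=-\theta_t(1+g^2)/(fg)$, define the defect density
\begin{equation}\label{eq:defect}
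 \D=P\Bigl(y_\phi^2+\bigl(y_t^2+2|m_t|^2-2\xi y_t-\xi^2\tanh y\bigr)+\xi^2[\tanh]\Bigr).
\end{equation}

\begin{lemma}\label{lem:defect}
Let $m\colon B_\rho\to\Sph$ be smooth with $m_3>0$. Then $\D\ge0$. If $\D\equiv0$, then $m=(f\,Ox/|x|,g)$ for some $O\in O(2)$.
\end{lemma}

\begin{proof}
Since $m_t$ is tangent to the sphere, $m_3^2y_t^2\le(1-m_3^2)|m_t|^2$. We have $|\tanh y|=(1-m_3^2)/(1+m_3^2)$, so this inequality can be written as
\[
 y_t^2\le|\tanh y|\,\bigl(y_t^2+2|m_t|^2\bigr).
\]
Hence $2\xi y_t\le\xi^2|\tanh y|+y_t^2+2|m_t|^2$, and the middle term of~\eqref{eq:defect} is nonnegative. The last term is nonnegative because $\tanh$ is strictly convex on $(-\infty,0]$.

If $\D\equiv0$, strict convexity and $\xi\ne0$ give $y=y_0$. Thus $u=fw$ with $|w|=1$, and the middle term equals $2f^2|w_t|^2$. So $w$ depends only on $\phi$. Letting $r\to0$ gives $w=Ox/|x|$ with $O=Du(0)/\theta'(0)$. This matrix is orthogonal because $|w|=1$.
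\end{proof}

Let $K_0$ be the value of $K$ for the radial map and $q=1$. Set
\[
 \Pi=2P\xi-P_t,\qquad G=T(K-K_0)-P\av{v}_t-\Pi\av{v}.
\]

\begin{proposition}\label{prop:identity}
Let $m$ solve~\eqref{eq:weighted} on $B_\rho$, with $m_3>0$. Then
\begin{equation}\label{eq:identity}
 G_t=\av{\D}+2r^2T\av{\omega(e^{2y}-1)+f^2-2v}.
\end{equation}
If $m(0)=e_3$, then $G\to0$ as $r\to0$.
\end{proposition}

\begin{proof}
Direct differentiation gives
\[
 P_t=\frac{2g\theta_{tt}}{f^3}-\frac{2(1+2g^2)\theta_t^2}{f^4},
 \qquad 2P\xi=-\frac{4(1+g^2)\theta_t^2}{f^4},
\]
and therefore
\begin{equation}\label{eq:Pi}
 \Pi=-\frac{2\theta_t^2}{f^4}-\frac{2g\theta_{tt}}{f^3}.
\end{equation}
By~\eqref{eq:ode}, the last term is $-2(1-r^2)T$. We differentiate once more and use~\eqref{eq:ode} and $\sech y_0=2g/(1+g^2)$ to obtain
\begin{equation}\label{eq:Pit}
 \Pi_t=\frac{8g\theta_t^3}{f^5}+4r^2T=P\xi^2\sech^2y_0+4r^2T .
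\end{equation}
Equations~\eqref{eq:K1} and~\eqref{eq:K2}, with $T_t=-P$, give
\begin{multline*}
 \bigl(TK-P\av y_t\bigr)_t=2r^2T\av{\omega(e^{2y}-1)}\\
 +P\av{y_\phi^2+y_t^2+2|m_t|^2-2\xi y_t}+\Pi\av y_t .
\end{multline*}
For the radial map, the first mean on the right is $-f^2$ and the second is $\xi^2\tanh y_0$. Subtract the radial identity, then subtract $(\Pi\av v)_t$ and use~\eqref{eq:Pit}. This gives~\eqref{eq:identity}.

Suppose that $m(0)=e_3$. Then $1-m_3^2=O(r^2)$ and $K\to0$, so~\eqref{eq:K1} gives $K=O(r^4)$, and likewise $K_0=O(r^4)$. The function $v$ is smooth and vanishes to second order at the origin. Hence $\av v=O(r^2)$ and $\av v_t=2\av v+O(r^3)$. With $b=\theta'(0)$, we have
\[
 T\sim(br)^{-2},\qquad P\sim2(br)^{-2},\qquad \Pi\sim-4(br)^{-2}.
\]
The leading parts of the last two terms of $G$ cancel, and $G\to0$.
\end{proof}

\section{The sharp bound and its equality case}\label{sec:sharp}

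\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Translate $x_0$ to the origin, and take $\rho=\infty$ and $q=1$. We first show that $G\to0$ at infinity. By~\eqref{eq:K1}, $|K|\le r^2$. By~\eqref{eq:K2}, the function $s=\av y_t$ therefore satisfies
\[
 s_t+s^2\le r^2 .
\]
Since $s\to0$ at the origin, $s\le r^2/2$. Suppose that $s\le-4r_1$ at some radius $r_1\ge1$. On the following $t$-interval of length one, we would have $s_t\le-s^2/2$, and $s$ would blow up within time $1/2$. Thus $s\ge-4r$ for $r\ge1$. The same bounds hold for the vortex, so $K-K_0$, $\av v_t$, and $\av v$ are all $O(r^2)$. The coefficients $T$, $P$, and $\Pi$ decay exponentially by Lemma~\ref{lem:profile}. Hence $G\to0$.

Since $Tg^2=T-g^2$, we have
\[
 T(e^{2y}-g^2-2v)=T(e^{2v}-1-2v)-(m_3^2-g^2).
\]
Integrating~\eqref{eq:identity} and using~\eqref{eq:mass}, we obtain
\begin{equation}\label{eq:exact}
 \frac1\pi\int_{\R^2}m_3^2\,dx-1
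 =\int_{-\infty}^\infty\av{\D+2r^2T(e^{2v}-1-2v)}\,dt ,
\end{equation}
where both sides may be infinite. The right-hand side is nonnegative. If it vanishes, Lemma~\ref{lem:defect} shows that $m$ is a vortex. Conversely, a vortex gives equality by~\eqref{eq:mass}.
\end{proof}

\section{Entire minimizers}\label{sec:entire}

We now verify the hypotheses of Theorem~\ref{thm:sharp} for minimizers. The growth and degree arguments follow the scheme of Sandier and Shafrir~\cite{Sa,Sh}; compare also~\cite{HL}. We include them to keep the proof self-contained.

\subsection{Logarithmic growth}

\begin{lemma}\label{lem:growth}
An entire minimizer satisfies $E(m;B_r)\le C\log r$ for $r\ge4$.
\end{lemma}

\begin{proof}
We use the averaged projection of Hardt, Kinderlehrer, and Lin~\cite{HKL}. Regard $E=E(m;B_r)$ as a function of $t$, and let $\lambda=E_t/r$ be the integral of the energy density over $\partial B_r$. Define $U\colon B_r\to\R^3$ as follows. Its horizontal part is the harmonic extension of $u|_{\partial B_r}$, and
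\[
 U_3(x)=m_3\Bigl(\frac{rx}{|x|}\Bigr)\Bigl(1-\frac{r-|x|}{\delta}\Bigr)_+,
 \qquad\delta=\min\bigl\{1,\sqrt{r/\lambda}\bigr\}.
\]
By Fourier series, the horizontal part has Dirichlet energy at most $2\pi\av{|u_\phi|^2}^{1/2}\le C\sqrt{r\lambda}$. Also,
\[
 \int_{B_r}\bigl(|\nabla U_3|^2+U_3^2\bigr)\,dx\le C\bigl(\delta\lambda+\delta^{-1}\min\{\lambda,r\}\bigr)\le C\sqrt{r\lambda}.
\]

Let $Z$ be the cylinder $\{z_1^2+z_2^2\le1/4,\ |z_3|\le1/r\}$. Almost every $z\in Z$ lies outside the image of the Lipschitz map $U$. For such $z$, let $n(x)$ be the point where the ray from $z$ through $U(x)$ meets $\Sph$. Then $n=m$ on $\partial B_r$, and
\[
 |\nabla n|^2+n_3^2\le C\,\frac{|\nabla U|^2+U_3^2+r^{-2}}{|U-z|^2}.
\]
The mean of $|U-z|^{-2}$ over $z\in Z$ is at most $C\log r$, uniformly in $U$. Minimality therefore gives
\[
 E\le C_1t\bigl(1+\sqrt{E_t}\bigr).
\]
If $E(t_0)\ge4C_1t_0$, then $E\le4C_1t_0\sqrt{E_t}$ on $[t_0,2t_0]$. Integrating $E_t/E^2$ over this interval gives $E(t_0)\le16C_1^2t_0$.
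\end{proof}

\subsection{Degree and polarity}

\begin{proposition}\label{prop:necessary}
An entire minimizer is a constant on the equator or a vortex.
\end{proposition}

\begin{proof}
Let $\ell=\liminf_{t\to\infty}E/(2\pi t)$, which is finite by Lemma~\ref{lem:growth}. Identity~\eqref{eq:K1} requires no sign condition, and it gives
\[
 E_t=2\int_{B_r}m_3^2\,dx+4\pi\av{|m_t|^2}.
\]
Hence $\int_{\R^2}m_3^2\,dx\le\pi\ell$, and $r^2\av{m_3^2}$ is integrable in $t$. For each integer $j$, the means of $E_t/(2\pi)+jr^2\av{m_3^2}$ over $[0,t]$ therefore have lower limit $\ell$. So there are radii $r_j\to\infty$ on which
\begin{equation}\label{eq:good}
 \av{|m_\phi|^2}\le\ell+1/j,\qquad r_j^2\av{m_3^2}\to0 .
\end{equation}
In particular, $m_3\to0$ uniformly on these circles. Along a subsequence, $u=|u|e^{i(d\phi+\psi_j)}$ there, with a fixed integer $d$ and periodic $\psi_j$. By~\eqref{eq:good}, $d^2\le\ell$.

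On $r_j/2<r<r_j$, interpolate linearly from $m_3$ to $0$ and from $\psi_j$ to its mean. By~\eqref{eq:good}, this costs bounded energy. Fill $B_{r_j/2}$ with a dilate of a fixed equator-valued map having $|d|$ singularities of degree $\pm1$, and smooth each singularity by a sphere-valued core of unit radius. Minimality gives $E(m;B_{r_j})\le2\pi|d|\log r_j+C$. Consequently,
\[
 d^2\le\ell\le|d| .
\]
If $d=0$, then $m_3\equiv0$ and the total energy is finite. The phase of $u$ is then harmonic with finite energy, so $m$ is constant.

Otherwise $|d|=\ell=1$. Then $u$ has a zero and $\int m_3^2\le\pi$. It remains to show that $m_3$ has one sign. The map $\hat m=(u,|m_3|)$ has the same energy density as $m$. Suppose that a compact perturbation $n$ of $\hat m$ lowers the energy by $\varepsilon>0$. On $B_{e^{-\delta}r_j}$, use $n(e^\delta x)$, whose energy is at most $E(n;B_{r_j})$. On the remaining annulus in $B_{r_j}$, keep the boundary phase of $u$ and interpolate the third component from $|m_3|$ to $m_3$. This costs at most
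\[
 C\delta+C\delta^{-1}\av{m_3^2}(r_j),
\]
which is less than $\varepsilon$ if we first take $\delta$ small and then $j$ large. That contradicts the minimality of $m$.

Thus $\hat m$ is an entire minimizer, and hence a solution. It takes the value $e_3$, so $|m_3|>0$ everywhere. Theorem~\ref{thm:sharp} now shows that $m$ is a vortex.
\end{proof}

\subsection{Limits of large discs}
For a solution of~\eqref{eq:EL}, the tensor
\[
 2\partial_im\cdot\partial_jm-\delta_{ij}(|\nabla m|^2+m_3^2)
\]
is divergence free. For $0\le c\le1$, pair it with the holomorphic vector field $Y(z)=(z+cR)(1+cz/R)$. Put
\[
 W_c(x)=1+c^2+2cx_1/R .
\]
Then $\operatorname{div}Y=2W_c$, and $Y=RW_c\nu$ on $\partial B_R$. Every solution with the boundary values~\eqref{eq:bc} therefore satisfies
\begin{equation}\label{eq:poho}
 \frac1\pi\int_{B_R}W_c\,m_3^2\,dx+\frac R{2\pi}\int_{\partial B_R}W_c\,|\partial_\nu m|^2\,ds=1+c^2 .
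\end{equation}

\begin{lemma}\label{lem:limit}
Let $m^j$ solve~\eqref{eq:EL} and~\eqref{eq:bc} on $\overline{B_{R_j}}$, with $m^j_3\ge0$ and $R_j\to\infty$. Suppose that $m^j(x_j)=e_3$. Along a subsequence, $m^j(x_j+\cdot)$ converges in $C^2_{\rm loc}(\R^2)$ to a vortex, and $|x_j|/R_j\to0$.
\end{lemma}

\begin{proof}
Taking $c=0$ in~\eqref{eq:poho} gives
\begin{equation}\label{eq:bounds}
 \int(m_3^j)^2\,dx\le\pi,\qquad\int_{\partial B_{R_j}}|\partial_\nu m^j|^2\,ds\to0 .
\end{equation}
With $y=\log m_3^j$, equation~\eqref{eq:EL} gives $|\nabla m^j|^2\le1-\Delta y-|\nabla y|^2$. Hence
\begin{equation}\label{eq:cacc}
 \int\chi^2|\nabla m^j|^2\,dx\le\int\bigl(|\nabla\chi|^2+\chi^2\bigr)\,dx,
 \qquad\chi\in C_c^\infty(B_{R_j}).
\end{equation}

We claim that $\max|\nabla m^j|$ is bounded. If not, rescale around a maximum point so that the maximum becomes one. Elliptic estimates give a nonconstant harmonic limit $n$ with $n_3\ge0$, on the plane or on a half-plane. On the plane, \eqref{eq:cacc} becomes $\int\chi^2|\nabla n|^2\le\int|\nabla\chi|^2$, and logarithmic cutoffs show that $n$ is constant. On a half-plane, the boundary value is a constant on the equator, and $\partial_\nu n=0$ by~\eqref{eq:bounds}. Hopf's lemma gives $n_3\equiv0$. The phase of $n$ is then harmonic, constant on the boundary, and has zero normal derivative, so $n$ is again constant. This proves the claim.

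If $R_j-|x_j|$ stayed bounded along a subsequence, the translates would converge to a solution $n$ on a half-plane that takes the value $e_3$. It would have $n_3\ge0$ inside and $n_3=\partial_\nu n_3=0$ on the boundary, contrary to Hopf's lemma. The limit is therefore an entire solution. By~\eqref{eq:bounds} and Theorem~\ref{thm:sharp}, it is a vortex.

Finally, rotate domain and target together so that $x_j=(a_jR_j,0)$ with $a_j\to a\ge0$. Since $W_1\ge0$, Fatou's lemma in~\eqref{eq:poho} with $c=1$ gives $2+2a\le2$. Thus $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Constants on the equator have zero energy. By Proposition~\ref{prop:necessary} and the invariances of $E$, it remains to show that one vortex is an entire minimizer. Let $m^j$ minimize $E$ on $B_j$ under~\eqref{eq:bc}. Replacing $m_3^j$ by its absolute value, we may assume $m_3^j\ge0$. The horizontal part has degree one on the boundary, so it has a zero. By Lemma~\ref{lem:limit}, translates of a subsequence converge to a vortex in $C^2_{\rm loc}$.

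Any compact perturbation of this limit can be joined to the translate of $m^j$ in a fixed annulus, by linear interpolation followed by projection onto $\Sph$. The additional energy tends to zero. Hence the limit is an entire minimizer.
\end{proof}

\section{Uniqueness on the disc}\label{sec:disc}

Let $m$ solve~\eqref{eq:EL} and~\eqref{eq:bc} with $m_3\ge0$. Its horizontal part has a zero, and after a rotation we may assume that $m(aR,0)=e_3$ with $0\le a<1$. In this section, $\theta$ is the profile on $(0,\rho)$, where
\[
 \rho=R(1-a^2).
\]
The M\"obius map
\[
 \Phi(\zeta)=R\,\frac{\zeta/\rho+a}{1+a\zeta/\rho},
 \qquad\Phi'(\zeta)=(1+a\zeta/\rho)^{-2},
\]
sends $B_\rho$ onto $B_R$. The map $\tilde m=m\circ\Phi$ solves~\eqref{eq:weighted} with $q=|\Phi'|^2$, and $\tilde m(0)=e_3$. We form $y$, $v$, $\D$, and $G$ from $\tilde m$.

\begin{proposition}\label{prop:disc}
With this notation,
\begin{equation}\label{eq:discineq}
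 \log(1+a^2)+\int_0^\rho\av\D\,\frac{dr}r\le L,
\end{equation}
where
\[
 L=\sum_{n\ge1}\Bigl((n+1)^3+\frac1n\Bigr)a^{2n}\int_0^\rho2rT\Bigl(\frac r\rho\Bigr)^{2n}dr .
\]
\end{proposition}

\begin{proof}
Put $s=(ar/\rho)^2$. The power series of $\Phi'$ gives $\av q=\sum_{n\ge0}(n+1)^2s^n$, and differentiation gives $\omega=(1-s)|1+a\zeta/\rho|^{-6}$. Thus
\[
 \av\omega=\sum_{n\ge0}(n+1)^3s^n,\qquad\av{\log\omega}=\log(1-s).
\]
Since $\omega e^{2y}\ge g^2(1+\log\omega+2v)$ and $g^2\le1$, identity~\eqref{eq:identity} implies
\[
 G_t\ge\av\D-2r^2T\bigl(\av\omega-1-\log(1-s)\bigr)-4r^2g^2\av v .
\]
By Hopf's lemma, $\tilde m_3/g$ is smooth and positive up to the boundary. At $r=\rho$ we have $T=P=0$ and $\Pi=-2\tau$, so $G=2\tau\av v$ there. By~\eqref{eq:mass},
\[
 \mu=2rg^2\,dr+\tau\delta_\rho
\]
is a probability measure on $(0,\rho]$. Integrating the inequality for $G_t$ gives
\begin{equation}\label{eq:vmean}
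 2\int\av v\,d\mu\ge\int_0^\rho\av\D\,\frac{dr}r-L .
\end{equation}

We now use~\eqref{eq:poho} with $c=a$. On $\overline{B_R}$ we have $W_a(z)\ge|1+az/R|^2$, and on $\partial B_\rho$ we have $|\tilde m_t|^2\ge\tau e^{2v}$. Changing variables and using $R\ge\rho$, we find
\begin{multline*}
 1+a^2\ge\int_0^\rho\av{e^{2v}|1+a\Phi/R|^2|\Phi'|^2}\,2rg^2\,dr\\
 +\tau\av{e^{2v}|1+a\Phi/R|^2|\Phi'|^{-1}}\Big|_{r=\rho}.
\end{multline*}
The harmonic functions $\log|\Phi'|$ and $\log|1+a\Phi/R|$ have circular means $0$ and $\log(1+a^2)$. Jensen's inequality therefore yields
\[
 \log(1+a^2)\ge2\int\av v\,d\mu+2\log(1+a^2).
\]
Together with~\eqref{eq:vmean}, this is~\eqref{eq:discineq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
If $a=0$, then $L=0$, so $\D\equiv0$. Lemma~\ref{lem:defect} and the boundary condition give $m=m_R^+$. This proves the last assertion. We next show that $a=0$ in the two stated ranges.

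By Lemma~\ref{lem:limit}, once $R$ is sufficiently large, every such solution has $a\le1/2$. Then $\rho\ge3R/4\ge2$, and the second bound in~\eqref{eq:cot} gives
\[
 L\le\frac{Ca^2}{\rho^2}\int_0^\rho r^3T\,dr\le\frac{C'a^2}{R^2}.
\]
Since $\log(1+a^2)\ge a^2/2$, inequality~\eqref{eq:discineq} forces $a=0$ when $R^2>2C'$.

For every $R$, the first bound in~\eqref{eq:cot} gives
\[
 \int_0^\rho2rT\Bigl(\frac r\rho\Bigr)^{2n}dr\le\frac{\rho^2}{2n(n+1)(n+2)} .
\]
Since $(n+1)^3+1/n\le\frac32n(n+1)(n+2)$, it follows that
\[
 L\le\frac34\,\frac{\rho^2a^2}{1-a^2}=\frac34R^2a^2(1-a^2).
\]
If $R\le1$ and $a>0$, this is smaller than $\log(1+a^2)$. So again $a=0$.

Finally, global minimizers exist by the direct method. If $(u,m_3)$ is one, then so is $(u,|m_3|)$, and the latter must be $m_R^+$. Thus $m_3$ does not vanish in $B_R$, and the minimizers are exactly $m_R^\pm$.
\end{proof}

\section{A perpendicular applied field}\label{sec:field}

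A perpendicular field of strength $0<h<1$ changes the energy to
\[
 E_h(m)=\int\bigl(|\nabla m|^2+(m_3-h)^2\bigr)\,dx .
\]
The ground states form the parallel $\{m_3=h\}$, which shrinks to a point at the saturation value $h=1$. The radial equation becomes
\begin{equation}\label{eq:odeh}
 \theta_{tt}=fg-r^2f(g-h).
\end{equation}

\begin{theorem}\label{thm:field}
Let $0<h<1$. Equation~\eqref{eq:odeh} has a solution that increases from $0$ to $\arccos h$ on $(0,\infty)$. The nonconstant entire minimizers of $E_h$ are exactly the maps~\eqref{eq:vortex} with this profile and the plus sign. Moreover, every entire critical point with $m_3\ge h$ that takes the value $e_3$ satisfies
\begin{equation}\label{eq:sharph}
 \int_{\R^2}(m_3-h)^2\,dx\ge\pi(1-h^2),
\end{equation}
with equality exactly for these maps.
\end{theorem}

\begin{proof}
\emph{The profile.} Consider the solutions with $\theta\sim br$, $b>0$. For large $b$, the solution is close to $2\arctan(br/2)$ on the scale $1/b$, and it crosses $\arccos h$ while increasing. For small $b$, it is close on bounded intervals to a small multiple of $J_1(\sqrt{1-h}\,r)$, and $\theta_t$ vanishes first.

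At a first zero of $\theta_t$ with $\theta\le\arccos h$ we have $\theta_{tt}\le0$, and hence $g>h$. In fact $\theta_{tt}<0$, since otherwise $\theta_{ttt}=-2r^2f(g-h)<0$ would make $\theta_t$ negative just before. The two behaviors therefore define disjoint nonempty open sets of parameters. A remaining value of $b$ gives $\theta_t>0$ and $\theta<\arccos h$ for all $r$. Equation~\eqref{eq:odeh} forces the limit to be $\arccos h$.

Next, $(f^2-\theta_t^2)_t=-r^2\bigl((g-h)^2\bigr)_t\ge0$. Thus $\theta_t$ has a limit, which must be zero. Integration gives equality in~\eqref{eq:sharph} for the radial map.

\emph{The sharp bound.} Let $m(0)=e_3$. Put $F(y)=(e^y-h)^2$, which is convex on $[\log h,0]$. Keep the formulas for $P$, $\xi$, $\Pi$, $\D$, and $G$, but set
\[
 T=\frac1{f^2}-\frac1{1-h^2},\qquad
 K=\av{|m_\phi|^2-|m_t|^2+r^2\bigl(F(y)-F(0)\bigr)} .
\]
We still have $P=-T_t$. The identities~\eqref{eq:K1} and~\eqref{eq:K2} become
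\begin{align*}
 K_t&=2r^2\av{F(y)-F(0)},\\
 -K&=\av y_{tt}+\av{y_t^2+y_\phi^2+2|m_t|^2}+2hr^2\av{\cosh y-1}.
\end{align*}
Formula~\eqref{eq:Pi} is unchanged, and differentiating it with~\eqref{eq:odeh} gives
\[
 \Pi_t=P\xi^2\sech^2y_0+2r^2f^{-2}F'(y_0)+2hr^2P\sinh y_0 .
\]
The subtraction in the proof of Proposition~\ref{prop:identity} now yields
\begin{equation}\label{eq:identityh}
 G_t+\frac{2r^2}{1-h^2}\av{F(y)-F(y_0)}
 =\av{\D+2r^2f^{-2}[F]+2hr^2P[\cosh]} .
\end{equation}
All three terms on the right are nonnegative, and $G\to0$ at the origin as before.

We may assume that the integral in~\eqref{eq:sharph} is finite. Then $\gamma^2=r^2\av{F(y)+F(y_0)}$ is integrable in $t$. The functions $K-K_0$ and $v$ are bounded, and $T,P\to0$ at infinity. For $r\ge1$,
\[
 |\av v|\le C\gamma/r,\qquad |P_t|+|\Pi|\le C(1+r\gamma).
\]
Integrating the term $P\av v_t$ by parts, we conclude that the integral of $G$ over $[t,t+1]$ tends to zero. Hence $G\to0$ along a sequence of radii tending to infinity. Integration of~\eqref{eq:identityh} proves~\eqref{eq:sharph}, and Lemma~\ref{lem:defect} gives the equality case.

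\emph{Minimizers.} Section~\ref{sec:entire} applies with the following changes. In Lemma~\ref{lem:growth}, cut off $m_3-h$ instead of $m_3$. Center the cylinder $Z$ at $he_3$, give it radius $\frac12\sqrt{1-h^2}$, and take $r$ large. In Proposition~\ref{prop:necessary}, the degree comparison becomes
\[
 (1-h^2)d^2\le\ell\le(1-h^2)|d| .
\]
Thus a nonconstant minimizer has a zero of $u$ and satisfies $\int(m_3-h)^2\le\pi(1-h^2)$.

Define $\hat m$ by keeping the longitude and replacing $m_3$ by $\max\{|m_3|,h\}$. This map of the sphere is $1$-Lipschitz, and it strictly lowers the potential wherever $m_3<h$. The gluing on the circles $\partial B_{r_j}$ therefore shows that $m_3\ge h$. So $m$ is an equality case of~\eqref{eq:sharph}.

Conversely, minimizers on $B_R$ with boundary values $(\sqrt{1-h^2}\,x/R,h)$ satisfy $m_3\ge h$, by the same truncation. The Pohozaev identity gives~\eqref{eq:bounds} with $(m_3-h)^2$ in place of $m_3^2$ and $\pi(1-h^2)$ in place of $\pi$. Their third component solves
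\[
 -\Delta(m_3-h)+(1-m_3^2)(m_3-h)=|\nabla m|^2m_3 .
\]
Hence~\eqref{eq:cacc} still holds, and Hopf's lemma applies to $m_3-h$. As in Lemma~\ref{lem:limit}, a sequence of translates of these minimizers converges to an equality case of~\eqref{eq:sharph}. The limit is an entire minimizer, as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
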